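\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\Tr{\mathrm{Tr}}
\def\tr{\mathrm{tr}}
\def\Hom{\mathrm{Hom}}
\def\End{\mathrm{End}}
\def\Gr{\mathrm{Gr}}
\def\ct{\mathrm{ct}}
\def\cB{\mathcal{B}}
\def\cF{\mathcal{F}}
\def\cO{\mathcal{O}}
\def\cW{\mathcal{W}}
\def\ot{\otimes}
\def\la{\lambda}
\def\La{\Lambda}
\def\proof{\noindent{\bf Proof.} }
\def\qed{\hfill\rule{6.5pt}{6.5pt}\medskip}

\begin{document}

\title{Bethe subalgebras in $SU(n)$ Chern--Simons theory\\ and Goldman-type integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In \cite{G} commuting Hamiltonians on the moduli space of flat connections were attached to a pants
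decomposition of a surface. For $SU(2)$ they form a complete integrable system, and their quantizations
have a simple joint spectrum. For $SU(n)$, $n\ge3$, both properties fail. We restore them for all $n$
by means of the Bethe subalgebras of braided Yangians. Namely, in genus $g$ we exhibit $(g-1)(n^2-1)$
Wilson networks which act on the Verlinde space of every level as commuting normal operators with a simple
joint spectrum. Their classical limits form a real integrable system on the moduli space.
\end{abstract}

{\bf AMS Mathematics Subject Classification, 2020:} 57R56, 81R12, 53D30, 82B23

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of genus $g\ge2$, cut by $3g-3$ curves into $2g-2$ pairs of pants.
Consider the moduli space of flat $SU(n)$-connections on $\Sigma$. Its smooth part is a symplectic manifold of
dimension $2(g-1)(n^2-1)$. Its quantization at level $k\ge1$ is the {\em Verlinde space}, which splits into an
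orthogonal sum
\begin{equation}
\mathcal V_k(\Sigma)=\bigoplus_{\text{labellings}}\ \bigotimes_{\text{pants}}\Hom(Z,X_1\ot X_2).
\label{ver}
\end{equation}
Here the cutting curves are labelled by simple objects of the level $k$ fusion category, and $X_1,X_2,Z$ are the
labels of the suitably oriented boundary circles of a pair of pants \cite{T,BK}.

Each cutting curve gives $n-1$ functions on the moduli space, the traces of its holonomy in the fundamental
representations. These functions Poisson commute \cite{G}. Their quantum counterparts, the {\em curve operators},
act by scalars on the summands of (\ref{ver}) and distinguish them.

For $n=2$ nothing else is needed. The functions form the integrable system on which Jeffrey and Weitsman \cite{JW}
based their quantization, and the eigenvectors of the curve operators form the standard basis of
$\mathcal V_k(\Sigma)$ \cite{BHMV}. For $n\ge3$ each pair of pants carries $(n-1)(n-2)/2$ more degrees of freedom,
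and the factors in (\ref{ver}) have dimensions unbounded in $k$. Thus arises the problem of completing Goldman's
family by observables which are defined independently of the level and resolve all these multiplicities.
Its classical side appears in \cite{HJ}. The missing operators are also sought in gauge theories of class $S$,
where networks on a pair of pants were proposed for this role \cite{CGT}.

We solve this problem for all $n$, $k$ and $g$. Fix a number $s$, $|s|=1$, which is not a root of unity.
For a pair of pants with boundary holonomies $A$, $B$, $(AB)^{-1}$ set
\begin{equation}
\det\big(\alpha+\beta\,(A+sB)+\gamma\, sAB\big)=\sum_{i+j+l=n}\theta_{ijl}\,\alpha^i\beta^j\gamma^l .
\label{curve}
\end{equation}
The additional Hamiltonians are the $\theta_{ijl}$ with $i,j,l\ge1$. We quantize them by explicit networks
$\Theta_{ijl}$. Our main result, Theorem \ref{main}, says that these networks and the curve operators are commuting
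normal operators with a simple joint spectrum on $\mathcal V_k(\Sigma)$. Hence, they determine an orthogonal basis of
this space, up to rescaling its vectors.

The starting point is the theorem of Gurevich, Saponov and Slinkin \cite{GSS} that the $R$-traces of skew-symmetrized
products of the generating matrix of a braided Yangian commute. Their argument involves only a Hecke braiding and its
trace, and never the usual flip. So, it makes sense in the fusion category, whose objects are not vector spaces.

\begin{remark}\rm
Commuting transfer matrices built from Wilson lines go back to Alekseev \cite{A}. For complex connections on a pair of
pants, an integrable system was obtained in \cite{KO} from the dimer systems of \cite{GK}. Commuting flows on Hitchin
components were constructed in \cite{SWZ}. Concerning the spectrum, the closest result is due to Mukhin, Tarasov and
Varchenko \cite{MTV1}: the Gaudin algebra resolves the tensor product multiplicities of $GL(n)$, which is the case
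$k=\infty$ (see \cite{R} for other groups and \cite{MTV2} for Yangian chains of vector representations). We borrow
their strategy of combining self-adjointness with cyclicity, and their use of Weyl modules and spaces of polynomials.
However, the finite level case does not follow from theirs by deformation, since the labels grow with $k$ and the
multiplicities get truncated. We know of no earlier family of observables proved to be complete for all $n$ and $k$.
\end{remark}

In the next section we define the networks and show that they generate a commutative algebra closed under adjoints.
In section 3 we attach to each of its eigenvalues a rational curve in a Grassmannian. Simplicity of the spectrum is
deduced in section 4. The classical system is treated in section 5.

\section{Bethe subalgebras via Wilson networks}

Set $\ell=n+k$, $q=e^{i\pi/\ell}$, $p=q^2$ and $r_q=(q^r-q^{-r})/(q-q^{-1})$. We work in the unitary modular category
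of $SU(n)$ at level $k$. Let $V$ be its vector object and $c$ its braiding. It is convenient to give the objects integer
degrees, $\deg V=-\deg V^*=1$, and to multiply the braiding of objects of degrees $d,d'$ by $q^{dd'/n}$. We undo this
rescaling in the proof of Theorem \ref{main}. The symbol $\Tr_U$ denotes the right partial trace over $U$ multiplied by
$q^{(n-1)\deg U}$. The following facts can be found in \cite{W,B,BK}.
\begin{itemize}
\item The simple objects $X_\la$, $\deg X_\la=|\la|$, correspond to partitions with at most $n$ rows and
$\la_1-\la_n\le k$. Up to a change of degree, one can take $\la$ {\em reduced}, i.e.\ with $\la_n=0$.
\item The object $X_\la\ot V$ is the sum of the $X_\mu$ obtained by adding a box to $\la$, each taken once. The double
braiding acts on $X_\mu$ by $p^{\ct}$, where $\ct$ is the content (column minus row) of the added box.
\item The braiding $R=c_{V,V}$ satisfies $R-R^{-1}=q-q^{-1}$. For $r<\ell$ the skew-symmetrizer $A^{(r)}$ and the
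symmetrizer $S^{(r)}$ are defined. Their images $\La^r$ and $S^r$ vanish for $r>n$ and $r>k$ respectively, and are simple
otherwise. The dimension of $\La^r$ is the $q$-binomial coefficient, $\dim S^k=1$, and $\La^n$ is the unit object placed
in degree $n$.
\item The eigenvalues of the loops coloured by $\La^1,\dots,\La^{n-1}$ and encircling a simple object of a given degree
determine this object.
\end{itemize}

For morphisms $T,T':Y\ot V\to V\ot Y$ put $T*T'=(1\ot T')(T\ot1)$, and similarly for more factors. The crossings
$T_-=c_{V,Y}^{-1}$ and $T_+=c_{Y,V}$ are such morphisms. We say that $V$ passes over $Y$ in the first one and under $Y$
in the second. Naturality of the braiding gives, for any $T$,
\begin{equation}
R^{\pm1}\,(T*T_\pm)=(T_\pm*T)\,R^{\pm1}.
\label{nat}
\end{equation}

By a {\em module} we mean an object $Y$ with a series $T(x):Y\ot V\to V\ot Y$ such that $T(0)=T_-$ and
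\begin{equation}
\rho(x_1,x_2)\,\big(T(x_1)*T(x_2)\big)=\big(T(x_2)*T(x_1)\big)\,\rho(x_1,x_2),\qquad
\rho(x_1,x_2)=x_1R^{-1}-x_2R.
\label{rtt}
\end{equation}
This is the defining relation of the braided Yangian \cite{GS,GSS}, written for $L(u)=c_{V,Y}T(1/u)$.
The tensor product of modules is a module with $T=(T_{Y_1}\ot1)(1\ot T_{Y_2})$. By (\ref{nat}) and the Hecke condition,
for any object $X$ and $a\in\C^*$ the formula
$$
T(x)=\frac{a\,T_--x\,T_+}{a-x}
$$
defines an {\em evaluation module} $X(a)$. Note that (\ref{rtt}) also says that $T_Y(z)$ is a morphism of modules
$Y\ot V(z)\to V(z)\ot Y$. In particular, $\rho(z,z')$ is a morphism $V(z)\ot V(z')\to V(z')\ot V(z)$.

Write $T(x_1,\dots,x_r)=T(x_1)*\dots*T(x_r)$. A subobject $U\subset V^{\ot r}$ is called {\em stable} if this morphism
sends $Y\ot U$ into $U\ot Y$. For a quotient $U$ of two stable subobjects put
$$
t(U)=\Tr_U\big(c_{U,Y}\,T(x_1,\dots,x_r)|_U\big)\in\End(Y).
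$$
This expression is additive in exact sequences. Also, $t(U\ot U')=t(U')\,t(U)$, as one sees by taking the trace over $U'$
first and moving $t(U')$ through $c_{U,Y}$. By (\ref{rtt}), the kernel of $\rho(x_i,x_{i+1})$ acting in the positions
$i,i+1$ is stable. This kernel is the skew-symmetric part if $x_{i+1}=px_i$ and the symmetric part if $x_{i+1}=p^{-1}x_i$.

\begin{definition}\rm
For $r<\ell$ let $E_r(x)=t(\La^r)$, taken at the arguments $(p^{1-r}x,\dots,p^{-1}x,x)$. The subalgebra of $\End(Y)$
generated by the Taylor coefficients of $E_1,\dots,E_n$ is the {\em Bethe subalgebra} of $Y$.
\end{definition}

It acts on each space $\Hom(Z,Y)$ by composition. The next lemma and the idea of its proof are those of \cite{GSS}.

\begin{lemma}\label{comm}
The Bethe subalgebra is commutative.
\end{lemma}

\proof Consider the product of the operators $\rho$ which carries the arguments of $E_r(x)$ through those of
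$E_{r'}(x')$. It is invertible for generic $x/x'$, and by (\ref{rtt}) it intertwines the two corresponding products of
$T$. Up to a scalar, it equals $T(p^{1-r'}x',\dots,x')$ for the module $V(p^{1-r}x)\ot\dots\ot V(x)$. In this module
$\La^r$ is a submodule, being an intersection of kernels of morphisms, and $\La^{r'}$ is stable. Hence, our product maps
$\La^r\ot\La^{r'}$ onto $\La^{r'}\ot\La^r$, and $t(\La^r\ot\La^{r'})=t(\La^{r'}\ot\La^r)$. \qed

For the rest of this section let $X_1,X_2$ be simple and $Y=X_1(1)\ot X_2(1/s)$. Then
$$
(1-x)(1-sx)\,T(x)=T_--x\,T_\circ+sx^2\,T_+,
$$
$$
T_\circ=(c_{X_1,V}\ot1)(1\ot c_{V,X_2}^{-1})+s\,(c_{V,X_1}^{-1}\ot1)(1\ot c_{X_2,V}).
$$
We use the notation $[T_1\cdots T_r]=A^{(r)}(T_1*\dots*T_r)A^{(r)}$. Each $R$ acts on $\La^r$ by $-q^{-1}$. So, by
(\ref{nat}), the factors $T_\pm$ can be moved freely inside the brackets.

\begin{definition}\rm
For $i+j+l=n$ we set
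\begin{equation}
\Theta_{ijl}=\Tr_{\La^n}\big(c_{\La^n,Y}\,[T_-^i\,T_\circ^j\,T_+^l]\big)\in\End(X_1\ot X_2).
\label{Theta}
\end{equation}
\end{definition}

This is a combination of $2^j$ ribbon graphs in the complement of the strands $X_1,X_2$, i.e.\ in a thickened pair of
pants. The graphs depend neither on the labels nor on the level. In the classical limit the morphisms
$c_{V,Y}T_-$, $c_{V,Y}T_\circ$, $c_{V,Y}T_+$ turn into $1$, $A+sB$, $AB$, and (\ref{Theta}) turns into a nonzero multiple
of $\theta_{ijl}$.

\begin{proposition}\label{star}
The Bethe subalgebra of $Y$ is generated by the operators $\Theta_{ijl}$. If $|s|=1$, it is closed under taking adjoints.
\end{proposition}

\proof A factor $T_-$ put in the last position of a bracket cancels against the corresponding crossing of
$c_{\La^r,Y}$. The trace of $A^{(r)}$ over the last strand is a nonzero multiple of $A^{(r-1)}$ for $r\le n$. Therefore,
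adding factors $T_-$ only rescales the trace, and we obtain
\begin{equation}
E_r(x)\prod_{m=0}^{r-1}(1-p^{-m}x)(1-sp^{-m}x)=\sum_{j+l\le r}\kappa^r_{jl}\;x^{j+2l}\;\Theta_{n-j-l,\,j,\,l}.
\label{ETheta}
\end{equation}
Here $\kappa^r_{jl}$ is a nonzero multiple of the coefficient of $\beta^j\gamma^l$ in
$\prod_{m=0}^{r-1}(1+p^{-m}\beta+p^{-2m}\gamma)$. If $l=0$ or $j+l=r$, this coefficient is a power of $p$ times a
Gaussian binomial coefficient, which is nonzero as $r<\ell$. Induction on $j+l$ now expresses all $\Theta_{ijl}$ via the
coefficients of the $E_r$. This proves the first claim.

Define $\widetilde E_r(x)$ like $E_r(x)$, but with $c_{Y,\La^r}^{-1}$ in place of $c_{\La^r,Y}$. Now it is the factors
$T_+$ that can be added at will, and for $r=n$ the two crossings are proportional. Thus, $\widetilde E_r(x)$ is also a
combination of the $\Theta_{ijl}$. It remains to show that $E_r(x)^*$ is proportional to $\widetilde E_r(x)$ for generic
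$x$ with $|x|=1$.

For a single object $X$ put $P_i=[T_-^{r-i}T_+^i]:X\ot\La^r\to\La^r\ot X$ and $Q_i=P_i^*$. In both morphisms exactly $i$
strands pass under $X$. In particular, $Q_0=P_0^{-1}=c_{\La^r,X}$ and $P_r=Q_r^{-1}=c_{X,\La^r}$. Conjugation by the half
twist of $r+1$ strands sends the braid generator $\sigma_m$ to $\sigma_{r+1-m}$, and so it sends $P_i$ to $Q_{r-i}$. The
half twist of $r$ strands acts on $\La^r$ by a scalar. Hence, we get two equivalent identities
\begin{equation}
P_i\,Q_0=P_r\,Q_{r-i},\qquad Q_r\,P_i=Q_{r-i}\,P_0 .
\label{flip}
\end{equation}
They also hold for the analogous morphisms $P_i^\vee,Q_i^\vee$ built from $V^*$. Consider the operators
$$
w(i,j\,;i',j')=\Tr_{\La^r}\big((1\ot Q_{j'})(Q_jP_i\ot1)(1\ot P_{i'})\big)\in\End(X_1\ot X_2).
$$
By a planar isotopy we move the cup and the cap of the trace to the region between $X_1$ and $X_2$. Then $w$ becomes the
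operator $Q_jP_i\ot P^\vee_{j'}Q^\vee_{i'}$ on $X_1\ot\La^r\ot(\La^r)^*\ot X_2$, composed with this cup and this cap.
Applying (\ref{flip}) to both tensor factors, we find
$$
w(i,r\,;i',r)=w(0,r-i\,;0,r-i')=q^{2(n-1)r}\,w(r-i,0\,;r-i',0)^* .
$$

Let $\alpha_i(x)$ be the $i$-th elementary symmetric function of $-x,-p^{-1}x,\dots,-p^{1-r}x$. Up to scalar factors,
$$
E_r(x)=\sum_{i,i'}\alpha_i(x)\alpha_{i'}(sx)\,w(i,0\,;i',0),\qquad
\widetilde E_r(x)=\sum_{i,i'}\alpha_i(x)\alpha_{i'}(sx)\,w(i,r\,;i',r).
$$
On the unit circle we have $\alpha_i=\alpha_r\,\overline{\alpha_{r-i}}$, and the claim follows. \qed

\section{Difference equations at a root of unity}

By a {\em chain} we mean a module $Y=\bigotimes_i X_{\la^i}(a_i)$ with reduced partitions $\la^i$. We put
$$
W(x)=\prod_i\ \prod_{b\in\la^i}\big(1-p^{\ct(b)}x/a_i\big).
$$
A set $\{x:\ x^\ell=y_0\}$ with $y_0\ne0$ is called an {\em orbit}. The contents of a reduced partition lie between $2-n$
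and $k-1$, so the zeros of $W$ coming from a single factor do not fill an orbit.

We need a version of Cherednik's fusion procedure \cite{C}.

\begin{lemma}\label{fusion}
Let $z_1,\dots,z_N$ be the numbers $ap^{-\ct(b)}$, $b\in\la$, listed in any order, where $\la$ is reduced. Then
$X_\la(a)$ is a subquotient of the module $V(z_1)\ot\dots\ot V(z_N)$.
\end{lemma}

\proof Let $\la$ be obtained from $\mu$ by adding a box $b$, and $z=ap^{-\ct(b)}$. Let $M$ be the double braiding of
$X_\mu$ and $V$. The double braiding of $X_\mu\ot V$ and $V$ is $RMR$. For $Y=X_\mu(a)\ot V(z)$ the Hecke condition gives
\begin{align*}
(a-x)(z-x)\,c_{V,Y}T(x)&=(a-xRMR^{-1})(z-xR^2)\\
&=(z-x)(a-xRMR)-(q-q^{-1})\,x\,R\,(a-zM).
\end{align*}
The last term vanishes on $X_\la\ot V$. So, $X_\la(a)$ is a submodule of $Y$, and induction proves the lemma for one order.

Next, $\rho(z,z')$ is invertible unless $z'=p^{\pm1}z$. In the latter case the image of each of the morphisms
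$\rho(z,z')$, $\rho(z',z)$ is the kernel of the other. Therefore, the composition factors of
$V(z_1)\ot\dots\ot V(z_N)$ do not depend on the order. The module $X_\la(a)$ is simple, so it is one of them. \qed

Let $\tau$ be a formal variable with $\tau f(x)=f(px)\tau$. The following identity is a form of the truncated fusion
relations of Bazhanov and Reshetikhin \cite{BR}.

\begin{lemma}\label{trunc}
For any chain $E_n(x)=p^{\binom n2}\,W(px)/W(x)$. Moreover, there are rational functions $H_m(x)$ with values in the
Bethe subalgebra such that
\begin{equation}
\Big(\sum_{r=0}^n(-1)^rE_r(x)\,\tau^{-r}\Big)\Big(\sum_{m=0}^kH_m(x)\,\tau^{-m}\Big)=1-\tau^{-\ell}.
\label{fact}
\end{equation}
\end{lemma}

\proof For $m<\ell$ take the arguments $(x,p^{-1}x,\dots,p^{1-m}x)$. The subobjects $K_i=\ker(R_i-q)$ are stable, and we
put $H_m(x)=t(S^m)$, where $S^m=\bigcap K_i$. For $r<\ell$ the product of the operators $\rho$ reversing $r$ such
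arguments is a nonzero multiple of $A^{(r)}$ (see \cite{GSS}). Hence,
$$
A^{(r)}\,T(x,\dots,p^{1-r}x)=T(p^{1-r}x,\dots,x)\,A^{(r)},
$$
so that $E_r(x)$ is also the value of $t$ on the quotient $\La^r=V^{\ot r}/\sum K_i$.

The objects $\La^r\ot S^{m-r}$, $0\le r\le m$, thus become quotients of stable subobjects of $V^{\ot m}$. With the maps
induced by the identity they form the Koszul complex. It is exact for $0<m<\ell$ (cf.\ \cite{Gu}), because the projectors
$\Pi_r=A^{(r)}\ot S^{(m-r)}$ satisfy the homotopy identity
$$
(r+1)_q(m-r)_q\,\Pi_r\Pi_{r+1}\Pi_r+r_q(m-r+1)_q\,\Pi_r\Pi_{r-1}\Pi_r=m_q\,\Pi_r .
$$
Consequently, $\sum_r(-1)^rH_{m-r}(p^{-r}x)E_r(x)=0$ for $0<m<\ell$. This shows that the $H_m$ take values in the Bethe
subalgebra, and it proves (\ref{fact}) except for the coefficient of $\tau^{-\ell}$.

It remains to compute $E_n$ and $H_k$. Let $Y=V(z)$, and let $U$ be $\La^r$ or $S^r$, realized as a stable subobject with
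arguments $x_1,\dots,x_r$. If $x_j=z$ for some $j<r$, then $\rho(z,x_j)$ is a scalar and the next factor
$\rho(x_j,x_{j+1})$ annihilates $U$. So, $T(x_1,\dots,x_r)|_U$ has a pole only at $x_r=z$. Its values at $x=0,\infty$ give
$$
c_{U,V}\,T(x_1,\dots,x_r)|_U=\frac{z-x_r\,c_{U,V}c_{V,U}}{z-x_r}.
$$
The double braiding equals $p$ for $U=\La^n$ and $p^{-1}$ for $U=S^k$. The resulting scalars multiply under tensor
products. By Lemma \ref{fusion}, for any chain we get
$$
E_n(x)=q^{(n-1)n}\,\frac{W(px)}{W(x)},\qquad H_k(p^{-n}x)=q^{(n-1)k}\,\frac{W(x)}{W(px)}.
$$
The product of these expressions is $q^{(n-1)\ell}=(-1)^{n-1}$, as required. \qed

Let $\Gr$ be the Grassmannian of $n$-planes in the space of polynomials of degree less than $\ell$. We use two kinds of
Schubert cells in it. The planes having a basis of given distinct degrees $d_1,\dots,d_n$ form a {\em degree cell}, of
dimension $\sum d_i-\binom n2$. Further, let $m_t$ be the number of boxes of content $-t$ in a reduced partition $\la$.
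Let $\Omega_\la(a)$ consist of the planes on which
\begin{equation}
\text{the evaluation at } p^ta,\,p^{t+1}a,\dots,p^{n-1}a\ \text{ has rank }\min(n,n-t)-m_t
\label{rank}
\end{equation}
for all $-k\le t<n$. This rank equals the number of $i$ with $\la_i+n-i<n-t$. So, $\Omega_\la(a)$ is a Schubert cell of
codimension $|\la|$ for the flag of polynomials vanishing successively at $p^{n-1}a,\,p^{n-2}a,\dots$. Note that this
flag is opposite to the flag defined by the degree.

Now, fix a character of the Bethe subalgebra of a chain and regard the $E_r$ as scalar functions. Consider the equation
\begin{equation}
\sum_{r=0}^n(-1)^rE_r(x)\,f(p^{n-r}x)=0 .
\label{eq}
\end{equation}
Its polynomial solutions form a module over $\C[y]$, where $y=x^\ell$.

\begin{lemma}\label{sol}
Assume that the zeros of $W$ fill no orbit.

{\rm (a)} The module of polynomial solutions has a basis $f_i=\sum_{j<\ell}f_{ij}(y)x^j$, $1\le i\le n$. The maximal
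minors of $(f_{ij})$ have no common zeros, and so they define a morphism $\psi:\PP^1\to\Gr$. Moreover,
$$
C(x):=\det\big(f_i(p^tx)\big)_{0\le t<n}=x^{\binom n2}\,W(x)\,\varphi(y),
$$
where $\varphi$ is a polynomial with $\varphi(0)\ne0$.

{\rm (b)} If the orbit $x^\ell=y_0$ contains $a_i$ for at most one index $i$, then $\varphi(y_0)\ne0$.

{\rm (c)} If it contains $a_i$ for exactly one index $i$, then $\psi(y_0)\in\Omega_{\la^i}(a_i)$.

{\rm (d)} The degree cell $\Omega$ containing $\psi(\infty)$ is determined by the numbers $E_r(\infty)$. If $\varphi$ is
constant, then $\deg W=\ell\deg\psi+\dim\Omega$.
\end{lemma}

\proof (a) The ring $\C(x)[\tau^{\pm1}]$ is a domain and $1-\tau^{-\ell}$ is central in it. Hence, the two factors in
(\ref{fact}) commute. Therefore, every sequence $v_t\in\C(x)$ subject to
\begin{equation}
v_{t+n}=\sum_{r=1}^n(-1)^{r-1}E_r(p^tx)\,v_{t+n-r}
\label{rec}
\end{equation}
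is $\ell$-periodic. These sequences form an $n$-dimensional space over $\C(x)$, on which $\mathbb Z/\ell$ acts
semilinearly by $v_t(x)\mapsto v_{t+1}(p^{-1}x)$. By Galois descent, this space has a basis of invariant sequences,
i.e.\ of sequences $f(p^tx)$. So, the polynomial solutions form a free module of rank $n$. It is saturated in $\C[x]$,
which gives the claim about the minors.

Since $C(px)=E_n(x)C(x)$, the formula for $C$ holds with a rational $\varphi$. By the assumption on $W$, it has no poles
in $\C^*$. By saturation, the $f_i$ can be chosen with distinct orders at $x=0$, all less than $\ell$. The number $E_r(0)$
is the $r$-th elementary symmetric function of $1,p,\dots,p^{n-1}$. So, (\ref{eq}) forces these orders to be
$0,\dots,n-1$, and $C$ has order exactly $\binom n2$.

(b) By definition, $E_r$ can have poles only at the points $p^ja_i$, $0\le j<r$. Hence, the orbit contains $k$
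consecutive points $x_0,\dots,p^{k-1}x_0$ at which all $E_r$ are regular. If $C(x_0)=0$, a nontrivial constant combination
of the $f_i$ vanishes at $x_0,\dots,p^{n-1}x_0$. By (\ref{eq}), it vanishes on the whole orbit. This contradicts (a).

(c) Write $a=a_i$, $\la=\la^i$, $\epsilon=x-a$, and let $O$ be the ring of rational functions regular at $a$. The vectors
$w_j=(f_1(p^jx),\dots,f_n(p^jx))$ are $\ell$-periodic, satisfy (\ref{rec}) and span $O^n$. Fix $t$, $-k\le t<n$. Among
$w_t,\dots,w_{t+n-1}$, let those with index less than $n$ span the $O$-module $L$, and let the others span $L'$. By (a)
and (b), the colength of $L\oplus L'$ in $O^n$ is $m_t$.

We compute $w_{j+n}$ from (\ref{rec}) for $j=t,\dots,t+k-1$. In this range $E_r(p^jx)$ is regular at $a$ unless
$0\le j<r$, and then its pole is at most simple. Thus, a pole can occur only when a vector of index at least $n$ is
being computed, and only in front of a vector of index less than $n$. It follows that $w_t,\dots,w_{n-1}$ span $L$ and
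that $O^n\subset\epsilon^{-1}L\oplus L'$. Hence, $O^n=\widetilde L\oplus L'$, where
$\epsilon\widetilde L\subset L\subset\widetilde L$ and $\dim\widetilde L/L=m_t$. So, the image of $L$ modulo $\epsilon$
has dimension $\min(n,n-t)-m_t$. This is (\ref{rank}).

(d) Choose a frame $h_i=\sum_{j<\ell}h_{ij}(1/y)\,x^j$ of $\psi$ near $y=\infty$, whose values at $y=\infty$ have
distinct degrees $d_i$. As a Laurent series in $1/x$, the function $h_i$ has degree $d_i$ and solves (\ref{eq}). So, the
$p^{d_i}$ are the roots of $\sum_r(-1)^rE_r(\infty)\xi^{n-r}$, which determines $\Omega$. Finally, $\det(h_i(p^tx))$ has
degree $\sum d_i$, and hence $\deg C=\ell\deg\psi+\sum d_i$. \qed

\section{Simplicity of the spectrum}

We first study families of chains with at most one factor different from $V$. Let $z^0\in(\C^*)^N$ be a list in which
equal entries are adjacent, and let $G\subset S_N$ be its stabilizer. Consider the family of modules
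$V(z_1)\ot\dots\ot V(z_N)$ over a small $G$-invariant affine neighbourhood $D$ of $z^0$. The morphisms
$$
\frac{\rho(z_i,z_{i+1})}{q^{-1}z_i-qz_{i+1}},\qquad\text{where } z^0_i=z^0_{i+1},
$$
combined with the transpositions of the variables, are involutions satisfying the braid relations. So, they define an
action of $G$ on the sections of this family. The invariant sections form a module $\cW$ with coefficients in the regular
ring $\cO=\C[D]^G$.

The multiplicity spaces of $\cW$ are projective $\cO$-modules, whose ranks are the multiplicities in $V^{\ot N}$. The
group $G$ acts trivially on the fibre at $z^0$. By averaging, the evaluation $\cW\to V^{\ot N}$ at $z^0$ is surjective.
Hence, after shrinking $D$, the fibre of $\cW$ at any $z\in D$ is $V(z_1)\ot\dots\ot V(z_N)$. Also, the coefficients of
$\prod(1-x/z_i)$ are local coordinates on $D/G$ at $z^0$.

\begin{proposition}\label{smooth}
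Assume that the entries of $z^0$ fill no orbit. Let $Y$ be one of the modules $\cW$, $X_\la(a)\ot\cW$, $\cW\ot X_\la(a)$,
where $\la$ is reduced and the orbit of $a$ contains no entry of $z^0$. For a simple object $Z$ let $\cF=\Hom(Z,Y)$, and
let $\cB\subset\End_\cO(\cF)$ be generated by $\cO$ and the Bethe subalgebra. Then for every maximal ideal $\mathfrak m$
of $\cB$ lying over $z^0$ the ring $\cB_{\mathfrak m}$ is regular of dimension $N$, and $\cF_{\mathfrak m}$ is a free
$\cB_{\mathfrak m}$-module of rank one.
\end{proposition}

\proof First, we show that the spectrum is simple for generic $z$. For such $z$ the factors of the chain can be permuted,
so we put $X_\la(a)$, if present, on the left. Let $z_j=\zeta^{2j}$ and $\zeta\to\infty$. Then $E_r(\zeta^{2i+1})$ tends
to a nonzero multiple of the loop coloured by $\La^r$ around $X_\la\ot V^{\ot i}$. These loops determine the simple
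summand of $X_\la\ot V^{\ot i}$ for every $i$. Tensoring with $V$ is multiplicity free, so their joint spectrum is simple.
The same is then true for large $\zeta$, and hence for generic $z$.

The algebra $\cB$ is finite and torsion-free over $\cO$. Thus, $\mathcal S={\rm Spec}\,\cB$ is reduced, all its
components have dimension $N$ and dominate $D/G$, and $\cF$ has generic rank one on each of them. Every point of
$\mathcal S$ is a character of the Bethe subalgebra of a chain. After shrinking $D$, Lemma \ref{sol} applies to all of
them and gives maps $\psi$. By part (b), the polynomial $\varphi$ is constant on a dense subset of $\mathcal S$.

Next, we show that $\psi$ depends regularly on the point of $\mathcal S$. Define vectors $v_t$ by (\ref{rec}), starting
from the standard basis $v_0,\dots,v_{n-1}$. For an $n$-subset $J\subset\{0,\dots,\ell-1\}$ put
$$
\Delta_J(x)=x^{\binom n2}\,W(x)\,\det(v_t)_{t\in J}.
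$$
This is an element of $\cB[x]$ divided by a monic polynomial from $\cO[x]$. Let $\psi_I(y)$ be the maximal minors of
$(f_{ij})$ divided by $\varphi$. At every point of $\mathcal S$ the Cauchy--Binet formula gives
\begin{equation}
\Delta_J(x)=\varphi^{-1}\det\big(f_i(p^tx)\big)_{t\in J}
=\sum_I\det(p^{tj})_{t\in J,\,j\in I}\;\,x^{\sum_{j\in I}j}\;\psi_I(y).
\label{CB}
\end{equation}
The matrix $(p^{tj})_{0\le t,j<\ell}$ is invertible, so (\ref{CB}) can be solved for the $\psi_I$. On a dense subset of
$\mathcal S$ they are polynomials in $y$. Division with remainder over the reduced ring $\cB$ shows that
$\psi_I\in\cB[y]$. The minors themselves have no common zeros, so $\varphi$ is constant at every point of $\mathcal S$.

The operators $E_r(\infty)$ do not depend on $z$, so their eigenvalues are locally constant on $\mathcal S$. By Lemma
\ref{sol}(d), the cell $\Omega$ and the degree $d=\deg\psi$ are locally constant too. Thus, near $\mathfrak m$ we get a
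morphism from $\mathcal S$ to
$$
\mathcal Q=\{\psi\in{\rm Mor}_d(\PP^1,\Gr):\ \psi(\infty)\in\Omega,\quad \psi(a^\ell)\in\Omega_\la(a)\},
$$
where the last condition is omitted if $Y=\cW$. This morphism is injective on the tangent space at $\mathfrak m$. Indeed,
the functions $x^{\binom n2}WE_r$, $0\le r\le n$, are the $\Delta_J$ with $J=\{0,\dots,n\}\setminus\{n-r\}$. They are
recovered from $\psi$ by (\ref{CB}), the common factor being fixed by $W(0)=1$. In turn, the coefficients of $W$ provide
local coordinates on $D/G$.

The variety ${\rm Mor}_d(\PP^1,\Gr)$ is smooth of dimension $d\ell+nk$ \cite{FP}. The two cells are orbits of opposite
Borel subgroups of $GL(\ell)$, whose Lie algebras together span $gl(\ell)$. Hence, $\Omega\times\Omega_\la(a)$ is
transverse to the diagonal $GL(\ell)$-orbits in $\Gr\times\Gr$, and so to the equivariant map
$\psi\mapsto(\psi(\infty),\psi(a^\ell))$. Consequently, $\mathcal Q$ is smooth of dimension
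$$
d\ell+\dim\Omega-|\la|=\deg W-|\la|=N.
$$
The case $Y=\cW$ is the same with $\la=\emptyset$. So, the tangent space of $\mathcal S$ at $\mathfrak m$ has dimension at
most $N$, and $\cB_{\mathfrak m}$ is regular.

Finally, $\cF_{\mathfrak m}$ has depth $N$, since $\cF$ is projective over $\cO$. By the Auslander--Buchsbaum formula it
is free, and its rank is the generic one. \qed

This argument does not apply to two arbitrary factors, since it would require transversality of three Schubert conditions.
Instead, we combine the two cases already treated.

\begin{proposition}\label{cyclic}
Let $\la,\mu$ be reduced and $a^\ell\ne b^\ell$. Then for any simple $Z$ the space $\Hom(Z,X_\la(a)\ot X_\mu(b))$ is a
cyclic module over the Bethe subalgebra.
\end{proposition}

\proof Let $\cW$ and $\cW'$ be the families attached to the lists $ap^{-\ct}$ and $bp^{-\ct}$, where $\ct$ runs over the
contents of $\la$ and $\mu$ in increasing order. By Lemma \ref{fusion}, there are submodules
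$$
K_2\subset K_1\subset\cW,\qquad K_2'\subset K_1'\subset\cW',\qquad K_1/K_2\cong X_\la(a),\qquad K'_1/K'_2\cong X_\mu(b),
$$
which are preimages of submodules of the central fibres. Write $\cF(K,K')=\Hom(Z,K\ot K')$. This functor is exact in both
arguments.

Apply Proposition \ref{smooth} to $\cW\ot\cW'$, which is the family attached to the concatenated list. It suffices to
prove cyclicity after localization at each maximal ideal $\mathfrak m$ over this list. We identify
$\cF(\cW,\cW')_{\mathfrak m}$ with the regular local ring $\mathcal R=\cB_{\mathfrak m}$ of dimension $|\la|+|\mu|$. Then
$$
I_j=\cF(K_j,\cW')_{\mathfrak m},\qquad J_j=\cF(\cW,K'_j)_{\mathfrak m},\qquad j=1,2,
$$
become ideals of $\mathcal R$, and
\begin{equation}
\cF\big(X_\la(a),X_\mu(b)\big)_{\mathfrak m}=(I_1\cap J_1)\big/\big(I_2\cap J_1+I_1\cap J_2\big).
\label{quot}
\end{equation}
The modules $I_1/I_2=\cF(X_\la(a),\cW')_{\mathfrak m}$ and $J_1/J_2=\cF(\cW,X_\mu(b))_{\mathfrak m}$ are cyclic, again by
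Proposition \ref{smooth}.

The space $\cF(\cW/K_1,\cW')$ is a finitely generated projective module over the coefficient ring of $\cW'$. So,
$\mathcal R/I_1$ is zero or Cohen--Macaulay of dimension $|\mu|$. Similarly, $\mathcal R/J_1$ is zero or Cohen--Macaulay
of dimension $|\la|$. Their tensor product has finite length. Over a regular local ring, two Cohen--Macaulay modules of
complementary dimensions with this property have no higher Tor groups \cite[Ch.~V]{S}. Since
${\rm Tor}_1(\mathcal R/I_1,\mathcal R/J_1)=(I_1\cap J_1)/I_1J_1$, we get $I_1\cap J_1=I_1J_1$. Therefore, (\ref{quot}) is
a quotient of the cyclic module $(I_1/I_2)\ot_{\mathcal R}(J_1/J_2)$. \qed

We can now state the main result. We identify each pair of pants with a disc with two holes and use in (\ref{Theta})
the original, non-rescaled braiding.

\begin{theorem}\label{main}
Let $n\ge2$, $k\ge1$, $|s|=1$ and $s^{n(n+k)}\ne1$. For any pants decomposition of $\Sigma$ consider the cutting curves
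coloured by $\La^1,\dots,\La^{n-1}$ and, in each pair of pants, the networks $\Theta_{ijl}$ with $i,j,l\ge1$. The
corresponding $(g-1)(n^2-1)$ operators on $\mathcal V_k(\Sigma)$ are normal, commute with each other, and have a simple
joint spectrum.
\end{theorem}

\proof The number of operators is $(3g-3)(n-1)+(g-1)(n-1)(n-2)=(g-1)(n^2-1)$. The joint eigenspaces of the curve operators
are the summands of (\ref{ver}). A network in a pair of pants acts on the corresponding tensor factor only. So, it is
enough to consider a single space $\Hom(Z,X_\la\ot X_\mu)$ with reduced $\la,\mu$.

Rescaling the braiding multiplies the networks by nonzero numbers and replaces $s$ by $s'=s\,q^{2(|\la|-|\mu|)/n}$. We
have $|s'|=1$ and $(s')^\ell\ne1$. By Lemma \ref{comm} and Proposition \ref{star}, the $\Theta_{ijl}$ generate a
commutative algebra closed under adjoints. Thus, they are normal and simultaneously diagonalizable. By Proposition
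\ref{cyclic}, there is a cyclic vector, so all joint eigenspaces are one-dimensional.

It remains to discard the networks with a zero index. The operator $\Theta_{i0l}$ is proportional to a loop around
$X_\la\ot X_\mu$, and hence it acts by a scalar. Let $j\ge1$ and $il=0$. Take the coefficient of $x^{j+2l}$ in
(\ref{ETheta}) with $r=n$. On the left we have a scalar, by Lemma \ref{trunc}. On the right $\Theta_{ijl}$ occurs with a
nonzero coefficient, and the other terms involve only $\Theta_{i+t,\,j-2t,\,l+t}$ with $t\ge1$. So, $\Theta_{ijl}$ acts
as a combination of the identity and the networks with positive indices. \qed

\begin{remark}\rm
By Lemma \ref{sol}, the resulting basis vectors of $\Hom(Z,X_\la\ot X_\mu)$ are labelled by pairwise distinct rational
curves in $\Gr$ passing through three Schubert cells. This agrees with the relation between the Verlinde algebra and the
quantum cohomology of the Grassmannian \cite{Wi}.
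\end{remark}

\section{Goldman-type integrable systems}

In this section we return to the functions $\theta_{ijl}$ defined by (\ref{curve}).

\begin{proposition}
Let $|s|=1$. The fundamental traces along the cutting curves and the functions $\theta_{ijl}$, $i,j,l\ge1$, Poisson commute
on the moduli space of flat $SU(n)$-connections. Their linear span is closed under complex conjugation. If no pair of
pants is glued to itself, their differentials are independent on a dense open set.
\end{proposition}

Decompositions of the latter kind exist in every genus $g\ge2$. For them the real functions in the span form a completely
integrable system.

\medskip

\proof We absorb $s$ into $B$, so that $\det B=s^n$, and write
$$
\Phi=\alpha+\beta(A+B)+\gamma AB,\qquad F=\det\Phi .
$$
Since $F(w+u^2,-u,1)=\det\big(w+(A-u)(B-u)\big)$, the form $F$ does not change when $A$ and $B$ are interchanged. For
unitary $A,B$ and real $\alpha,\beta,\gamma$ we have $B\Phi^*A=\gamma+\beta(A+B)+\alpha BA$. Hence,
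$\overline{\theta_{ijl}}=s^{-n}\theta_{lji}$. Conjugation also permutes the fundamental traces. This proves the second claim.

Functions supported on disjoint subsurfaces commute \cite{G}, so for the first claim we may work in one pair of pants.
Its bracket comes from the fusion of two copies of the group \cite{AKM}. The fusion term vanishes on invariant functions
$f,h$, and what is left is a constant multiple of $\omega(t^2)$, where
$$
\omega(\phi)=\tr\big(\phi(A)[f_A,h_A]+\phi(B)[f_B,h_B]\big),\qquad df=\tr(f_A\,dA+f_B\,dB).
$$
This expression is not affected by the rescaling of $B$. Put $X=A-u$, $Y=B-u$, $X'=A-v$, $Y'=B-v$, where $u\ne v$. It
suffices to take $f=\frac1m\tr(XY)^m$ and $h=\frac1{m'}\tr(X'Y')^{m'}$. Then
$$
Xf_A=f_BY=P:=(XY)^m,\qquad f_AX=Yf_B=Q:=(YX)^m,
$$
and similarly for $h$, with matrices $P',Q'$. Clearly, $\omega(1)=0$. For $\phi=(t-u)(t-v)$ the two terms of
$\omega(\phi)$ equal $\pm\tr(PQ'-P'Q)$ and cancel. Finally, $\omega(t-u)=\tr\big((P-Q)(h_A-h_B)\big)$. From $PX=XQ$ and
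$YP=QY$ we get
$$
(u-v)(P-Q)=PX'-X'Q=Y'P-QY'.
$$
So, both $\tr((P-Q)h_A)$ and $\tr((P-Q)h_B)$ equal $\tr(PP'-QQ')/(u-v)$. Thus, $\omega$ vanishes on all quadratic
polynomials, and $\{f,h\}=0$.

Let us prove independence, first for complex matrices and one pair of pants. Take $B={\rm diag}(b_i)$, and let $A$ be upper
bidiagonal with diagonal entries $a_i$ and units above the diagonal. Here $a_i,b_i$ are generic with the prescribed
products. The matrix $\Phi$ is bidiagonal, with entries
$$
\Phi_{ii}=\xi_i=\alpha+\beta(a_i+b_i)+\gamma a_ib_i,\qquad \Phi_{i-1,i}=\eta_i=\beta+\gamma b_i .
$$
Up to signs, the nonzero entries of its adjugate matrix are
$$
\xi_1\cdots\xi_{i-1}\ \eta_{i+1}\cdots\eta_j\ \xi_{j+1}\cdots\xi_n,\qquad i\le j .
$$
They are linearly independent. Indeed, in a relation take the least $i$ which occurs, and the greatest $j$ occurring with
it. Divide by $\xi_1\cdots\xi_{i-1}$, restrict to the line $\xi_i=0$, divide by $\xi_{j+1}\cdots\xi_n$, and set $\xi_j=0$.
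Only $\eta_{i+1}\cdots\eta_j$ survives. It is nonzero, since $(b_t-a_i)(b_t-b_i)\ne(b_t-a_j)(b_t-b_j)$ for $i<t\le j$.
So, these entries form a basis of the ternary forms of degree $n-1$.

The spectra of $A$ and $B$ are disjoint, so the differential of $(A,B)\mapsto(A+B,AB)$ is invertible. Consequently, the
$\binom{n+2}2-1$ nonconstant coefficients of $F$ have independent differentials on $GL(n)^2$ at our point. On the other
hand, $F$ is determined linearly by the $\theta_{ijl}$ with positive indices and by
$$
F(\alpha,0,\gamma)=\det(\alpha+\gamma AB),\qquad F(u^2,-u,1)=\det(u-A)\det(u-B),
$$
because a nonzero multiple of $\beta(\alpha\gamma-\beta^2)$ contains a monomial divisible by $\alpha\beta\gamma$. Hence,
all coefficients of $F$ are polynomials in these $\theta_{ijl}$, the $3(n-1)$ boundary traces, $\det A$ and $\det B$. The
number of the listed functions is also $\binom{n+2}2-1$, so their differentials are independent. Therefore, with the
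determinants fixed, the remaining functions take all generic values.

Now, prescribe generic values of all $(g-1)(n^2-1)$ functions. The three boundary curves of each pair of pants are
distinct, so these values are realized on each pair of pants. The boundary holonomies are regular semisimple with matching
spectra, and they glue into a flat $SL(n,\C)$-connection on $\Sigma$. Thus, our functions are algebraically independent
on the complex character variety. This variety is irreducible \cite{RBC}, so every nonempty open subset of the irreducible
$SU(n)$-connections is Zariski dense in it. The last claim follows. \qed

We have not constructed global action variables for this system. In particular, we leave open whether its Bohr--Sommerfeld
fibres are counted exactly by the Verlinde formula, as they are for $n=2$ \cite{JW}.

\end{document}
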